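# Local PageRank, Local Clustering and Effective Resistance in Almost-Optimal Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertram and Jensen determine the complexity of PageRank estimation in undirected graphs when walks have constant expected length. Local clustering and effective resistance require long walks, and the open question there is how the running time must depend on the walk length. We settle this question up to subpolynomial factors.

We compute an ε-approximate PageRank vector in time $\tilde O(\varepsilon^{-1}\alpha^{-\eta})$ for every fixed $\eta>0$. This passes the $\alpha^{-1/2}$ dependence asked for by Fountoulakis and Yang, and gives local clustering in time almost linear in the target volume, whatever the conductance. We also show that estimating an effective resistance to additive error ε, given spectral gap γ, has complexity $\gamma^{-1}\varepsilon^{-2/3}$ up to subpolynomial factors.

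## 1. Introduction

### Setting

The graph $(V,E)$ is simple, connected and undirected, with $m\ge1$ edges. It is accessed by degree and neighbor queries. Real arithmetic has unit cost.

Let $d$ be the degree vector, $D=\operatorname{diag}(d)$, $A$ the adjacency matrix, $L=D-A$, and $\mathcal L=D^{-1/2}LD^{-1/2}$. Write $\operatorname{vol}(S)=\sum_{v\in S}d(v)$ and $\Phi(S)=|\partial S|/\operatorname{vol}(S)$. For a vector $\mu$, write $|\mu|=\|\mu\|_1$ and let $\operatorname{nnz}\mu$ be its support size. Vector inequalities are entrywise, and scalars stand for constant vectors.

For $a>0$ define
$$M_a=L+aD,\qquad G_a=M_a^{-1},\qquad \operatorname{pr}(\mu)=aDG_a\mu .$$
Then $\operatorname{pr}(\mu)$ is Personalized PageRank with source $\mu$ and stopping probability $\alpha$, where $a=\alpha/(1-\alpha)$. For lazy walks, $a=2\alpha/(1-\alpha)$. An *ε-approximate PageRank vector* is a nonnegative vector $\operatorname{pr}(\mu-r)$ with $0\le r\le\varepsilon d$. It is within $\varepsilon d$ of $\operatorname{pr}(\mu)$.

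### Best previous results

I cite from memory.

**Local PageRank.** Andersen, Chung and Lang (FOCS 2006) compute an ε-approximate vector in time $O(1/(\alpha\varepsilon))$. Fountoulakis, Roosta-Khorasani, Shun, Cheng and Mahoney (Math. Programming 2019) solve the $\ell_1$-regularized version, with parameter ρ, in time $\tilde O(1/(\alpha\rho))$. Fountoulakis and Yang (COLT 2022) asked for $\tilde O(1/(\sqrt\alpha\rho))$. Martínez-Rubio, Wirth and Pokutta (COLT 2023) obtained acceleration at the price of an extra support-size factor.

I also recall, less reliably, 2026 preprints giving $\tilde O(\varepsilon^{-2})$ by an active-set method (Wei and Yang), and follow-ups giving $\tilde O(1/(\sqrt\alpha\varepsilon))$ and $\tilde O(1/(\sqrt\alpha\rho))$. I treat all these bounds as known. No proof below depends on them.

**Local clustering.** For a target set of volume $K$ and conductance φ, the evolving-set algorithm of Andersen and Peres (STOC 2009) finds conductance $\tilde O(\sqrt\phi)$ in time $\tilde O(K/\sqrt\phi)$. The related 2-norm flow diffusion problem is due to Fountoulakis, Wang and Yang (ICML 2020). Chen, Peng and Wang (FOCS 2021) solve it in time nearly linear in the size of the *whole* graph.

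**Effective resistance.** Local algorithms go back to Andoni, Krauthgamer and Pogrow (ITCS 2019) and Peng, Lopatta, Yoshida and Goranci (KDD 2021). Cui, Wang and Wei (KDD 2025) achieve additive error ε in time $\tilde O(\gamma^{-7/3}\varepsilon^{-2/3})$. An $\alpha^{-1/2}$ PageRank routine, used in Section 7, would give $\tilde O(\gamma^{-4/3}\varepsilon^{-2/3})$. Yang, Li, Liao and Wang (COLT 2025) prove an $\Omega(1/\varepsilon)$ lower bound for *relative* error on expanders. I know of no previous bound tight in both γ and ε.

### New results

Let $\Lambda\ge2$ be the logarithm of the product of the relevant parameters, such as $1/a$, inverse accuracies, input length, and inverse failure probability $1/\delta$. The notation $\tilde O$ hides powers of Λ. Put
$$\Gamma(a)=\exp\Big(O\big(\sqrt{\log(2/a)\log\Lambda}\big)\Big).$$
By the AM–GM inequality, $\Gamma(a)=\tilde O(a^{-\eta})$ for every fixed $\eta>0$. The algorithms in Theorems 1–3 succeed with probability $1-\delta$.

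**Theorem 1 (PageRank).** Let $a,\varepsilon\in(0,1]$, $\mu\ge0$ and $|\mu|\le1$. In time $\tilde O(\operatorname{nnz}\mu+\Gamma(a)/\varepsilon)$ one can compute $x\ge0$ with
$$0\le\mu-M_ax\le\varepsilon d,\qquad \operatorname{vol}(\operatorname{supp}x)=O(\varepsilon^{-1}\log^2(2/a)).$$
In particular, $aDx$ is an ε-approximate PageRank vector.

Time $\Omega(1/\varepsilon)$ is necessary. In a star with $\lfloor1/(4\varepsilon)\rfloor$ leaves, seeded at its center, the leaves have total PageRank $1/(2+a)\ge1/3$, so each needs a nonzero output.

**Theorem 2 (regularized PageRank and flow diffusion).** Let $a\in[0,1]$, $\rho\in(0,1]$, and let μ be a probability vector. If $a=0$, assume $\operatorname{vol}(V)>1/\rho$. Put $a'=\max\{a,\rho^2/2\}$. The problem
$$\min_{x\ge0}F(x),\qquad F(x)=\tfrac12x^\top (L+aD)x-(\mu-\rho d)^\top x,$$
can be solved to any additive accuracy in time $\tilde O(\operatorname{nnz}\mu+\Gamma(a')/\rho)$.

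Up to scaling, this is $\ell_1$-regularized PageRank when $a>0$, and the dual of 2-norm flow diffusion when $a=0$.

**Theorem 3 (clustering).** There is an algorithm that takes a seed $s$, a bound $K$ and $\phi\in(0,1/4]$, runs in time $K^{1+o(1)}$ for constant δ, and has the following guarantee. If $\operatorname{vol}(C)\le K$ and $\Phi(C)\le\phi$, then for seeds forming at least half the volume of $C$, it returns a set $U$ with
$$\operatorname{vol}(U)\le32K,\qquad \Phi(U)\le14\sqrt{\phi\ln(8K)}.$$

**Theorem 4 (effective resistance).** Let $\gamma,\varepsilon\in(0,1]$ be given, with $\lambda_2(\mathcal L)\ge\gamma$. Put $Q=\min\{m,\gamma^{-1}\varepsilon^{-2/3}\}$.

1. The effective resistance $R(s,t)$ can be estimated within $\pm\varepsilon$, with probability $2/3$, in time $\tilde O(\Gamma(\gamma)Q)$.
2. For all sufficiently small $\gamma,\varepsilon$ and sufficiently large $m$, this requires $\Omega(Q)$ queries, even with the JUMP, NEIGH-SORTED and ADJ queries of Bertram and Jensen.

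### Where the ideas come from

Bertram and Jensen (arXiv, February 2026) get their upper bounds by combining the push invariant with reversibility, $d(u)\pi(u,v)=d(v)\pi(v,u)$, building on Lofgren, Banerjee and Goel. They get their lower bounds by hiding a degree-preserving edge swap. We use both ideas.

Here reversibility is the symmetry of $G_a$. Our algorithm ensures that earlier residuals have little influence on later ones. Reversibility gives the converse, so the residuals are almost orthogonal. The lower bound hides many swaps in parallel.

Growing a set by repeated linear solves, and measuring progress by energy, come from the active-set work above. The new step is a recursion that shortens the walks by an arbitrary factor while increasing total problem size by only a polylogarithmic factor.

## 2. Preliminaries

For $S\subseteq V$, let $G_a^S$ be the inverse of the principal submatrix $M_a[S,S]$, padded with zeros. Define
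$$H_a^S=I-M_aG_a^S,\qquad \mathcal E_a(\sigma)=\sigma^\top G_a\sigma .$$
Thus $H_a^S\mu$ is the residual left after pushing all mass out of $S$. We call $G_a\mu$ the *potential* of μ. Throughout, $\mu,\sigma\ge0$.

**(P1)** The matrix $G_a^S$ is symmetric. By its Neumann series, it is entrywise nonnegative, increasing in $S$ and decreasing in $a$. Also $G_a(v,v)\ge1/((1+a)d(v))$.

**(P2)** Since $M_a\mathbf 1=ad$, we have $G_ad=1/a$. Hence all entries of $G_a$ are at most $1/a$, and $d^\top G_a\mu=|\mu|/a$. In particular,
$$\operatorname{vol}\{v:(G_a\mu)(v)>\theta\}\le|\mu|/(a\theta).$$

**(P3)** For $q\ge1$ we have $M_{q^2a}\preceq q^2M_a$, so $G_a\preceq q^2G_{q^2a}$ in the semidefinite order.

**(P4)** The vector $H_a^S\mu$ is zero on $S$ and equals $\mu+AG_a^S\mu$ elsewhere. So $H_a^S$ is entrywise nonnegative, and $|H_a^S\mu|=|\mu|-ad^\top G_a^S\mu\le|\mu|$. The push invariant reads
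$$G_a\mu=G_a^S\mu+G_aH_a^S\mu. \tag{1}$$
If $S\subseteq S'$, then $H_a^{S'}H_a^S=H_a^{S'}$, because $H_a^{S'}M_ax=0$ for every $x$ supported in $S'$.

**(P5)** Let $\sigma'=H_a^S\sigma$. Take the inner product of (1), applied to σ, with $\sigma'$ and with σ. By symmetry of $G_a$,
$$\sigma'^\top G_a\sigma=\mathcal E_a(\sigma'),\qquad \mathcal E_a(\sigma)-\mathcal E_a(\sigma')=\sigma^\top G_a^S\sigma .$$

**(P6) Maximum principle.** If $G_a\sigma\le\theta$ on $\operatorname{supp}\sigma$, where $\theta\ge0$, then this holds everywhere. Indeed, off the support the potential is $1/(1+a)$ times its average over the neighbors, so it has no positive maximum there.

**Definition.** A set $S$ is an *$(a,\theta)$-cover* of μ if $G_a\mu\le\theta$ outside $S$.

For such a set, (1) and (P6) give
$$0\le(G_a-G_a^S)\mu\le\theta\quad\text{everywhere}. \tag{2}$$

**Linear solver** (Spielman and Teng, SIMAX 2014). Given a consistent symmetric diagonally dominant system $Mx=c$ with $z$ nonzeros, one can compute $y$ with $\|y-x\|_M\le\zeta\|x\|_M$, with probability $1-\delta$, in time $z\operatorname{polylog}(z/(\zeta\delta))$.

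Since $M_a[S,S]\succeq aI$, this approximates $G_a^S\mu$ entrywise within $\zeta|\mu|/a$, in time $\tilde O(\operatorname{vol}(S)+\operatorname{nnz}\mu)$.

## 3. Covers for short walks give covers for long walks

**Lemma 5.** Let $q,h$ be positive integers, $b=q^2a$ and $T=2qh^2$. Suppose $|\mu|/a\le2^hq\tau$. Let $\varnothing=S_0\subseteq S_1\subseteq\dots\subseteq S_T$ and put $\mu_j=H_a^{S_j}\mu$. Assume that
$$S_j\text{ is a }(b,\tau)\text{-cover of }\mu_0+\dots+\mu_{j-1}\qquad(1\le j\le T). \tag{3}$$
Then $S_T$ is an $(a,7hq\tau)$-cover of μ.

**Proof.**

*Step 1: energy contracts in $2q$ rounds.* Fix $i\le T-2q$ and any vector $0\le\sigma\le\mu_i$. For $j\ge i$, put $\sigma_j=H_a^{S_j}\sigma$ and $E_j=\mathcal E_a(\sigma_j)$. By (P4), we have $\sigma_i=\sigma$, $0\le\sigma_j\le\mu_j$ and $|\sigma_j|\le|\sigma|$.

By (P5), the $E_j$ are nonincreasing, and $\sigma_j^\top G_a\sigma_l=E_j$ for $i\le l\le j$. So $\nu=\sum_{j=i}^{i+2q-1}\sigma_j$ satisfies
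$$4q^2E_{i+2q}\le\nu^\top G_a\nu\le q^2\,\nu^\top G_b\nu, \tag{4}$$
where the second inequality is (P3).

We bound the diagonal terms of $\nu^\top G_b\nu$ first. The set $S_{j+1}$ is a $(b,\tau)$-cover of $\sigma_j$. By (2), (P1) and (P5),
$$\sigma_j^\top G_b\sigma_j\le\sigma_j^\top G_b^{S_{j+1}}\sigma_j+\tau|\sigma|\le\sigma_j^\top G_a^{S_{j+1}}\sigma_j+\tau|\sigma|=E_j-E_{j+1}+\tau|\sigma|.$$

For the cross terms, $\sigma_j$ vanishes on $S_j$, so (3) gives
$$\sigma_j^\top G_b\sum_{i\le l<j}\sigma_l\le\tau|\sigma|.$$
By reversibility, the terms with $l>j$ have the same total as those with $l<j$. Therefore $\nu^\top G_b\nu\le E_i+6q\tau|\sigma|$, and (4) yields
$$E_{i+2q}\le\tfrac14E_i+\tfrac32q\tau|\sigma|. \tag{5}$$

*Step 2: the mass with high potential halves in $2qh$ rounds.* Suppose $i\le T-2qh$. By (P2), $E_i\le|\sigma|^2/a\le2^hq\tau|\sigma|$. Apply (5) successively to $\sigma_i,\sigma_{i+2q},\dots$, a total of $h$ times. Then $\sigma'=\sigma_{i+2qh}$ satisfies
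$$\mathcal E_a(\sigma')\le4^{-h}E_i+2q\tau|\sigma|\le3q\tau|\sigma|.$$
By Markov's inequality, the restriction of $\sigma'$ to $\{G_a\sigma'>6q\tau\}$ has mass at most $|\sigma|/2$. The remaining part of $\sigma'$ has potential at most $6q\tau$ on its own support, and hence everywhere by (P6).

*Step 3: iterate.* We claim that for $e=0,\dots,h$ there is a decomposition into nonnegative vectors
$$\mu_{2qhe}=\sigma+\omega,\qquad|\sigma|\le2^{-e}|\mu|,\qquad G_a\omega\le6eq\tau .$$
For $e=0$, take $\omega=0$. For the inductive step, apply $H_a^{S_{2qh(e+1)}}$ to both parts. By (1), this does not increase the potential of ω. Split the image of σ as in Step 2 and move its low-potential part into ω. This proves the claim.

At $e=h$ we get $G_a\mu_T\le6hq\tau+2^{-h}|\mu|/a\le7hq\tau$. Outside $S_T$, equation (1) gives $G_a\mu=G_a\mu_T$. ∎

## 4. Finding a cover in almost-linear time

Define the *size* of an instance $(a,\mu,\theta)$ to be $W=|\mu|/(a\theta)$.

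**Proposition 6.** For $0<a\le2$, an $(a,\theta)$-cover of μ with volume $\tilde O(\Gamma(a)W)$ can be found, with probability $1-\delta$, in time $\tilde O(\operatorname{nnz}\mu+\Gamma(a)W)$.

### The algorithm

The integers $q,h$ are global parameters, fixed below. Put $T=2qh^2$ and $\kappa=\lfloor\log_2T\rfloor+1$.

Covering every prefix in (3) separately would be too expensive, so we use the dyadic blocks of a Fenwick tree. For $1\le j\le T$, let $I_j=\{j-2^v,\dots,j-1\}$, where $2^v$ is the largest power of two dividing $j$. Each index belongs to at most κ blocks. Each prefix $\{0,\dots,j-1\}$ is a disjoint union of at most κ blocks $I_{j'}$ with $j'\le j$.

**Cover$(a,\mu,\theta)$**

1. If $W\le1$, return $\varnothing$.
2. If $a\ge1$, run ordinary push. Start with $x=0$ and maintain $r=\mu-M_ax$. While some $r(v)>a\theta d(v)$, increase $x(v)$ by $r(v)/((1+a)d(v))$. Return $\operatorname{supp}x$.
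3. Draw $N=\lceil8hW\rceil$ independent vertices from $\mu/|\mu|$. Let $\tilde\mu$ put mass $|\mu|/N$ on each sample.
4. Put $S_0=\varnothing$ and $\tau=\theta/(14hq)$. For $j=1,\dots,T$:
   - Compute $\hat\mu_{j-1}\ge H_a^{S_{j-1}}\tilde\mu$ with $|\hat\mu_{j-1}|\le2|\mu|$.
   - Set $S_j=S_{j-1}\cup\textbf{Cover}\big(q^2a,\ \sum_{i\in I_j}\hat\mu_i,\ \tau/\kappa\big)$.
5. Return $S_T$.

In line 4, take $\hat\mu=\tilde\mu$ if the current set $S$ is empty. Otherwise, run the solver and shift its answer upward on $S$. This gives $y$ supported in $S$ with
$$0\le y-G_a^S\tilde\mu\le|\mu|/\operatorname{vol}(S).$$
Let $\hat\mu$ be $\tilde\mu+Ay$ outside $S$ and zero on $S$. By (P4) it has both required properties, and $\operatorname{nnz}\hat\mu\le N+\operatorname{vol}(S)$.

### Proof of Proposition 6

**Base cases.** Line 1 is correct because $G_a\mu\le|\mu|/a=W\theta$.

In line 2, a push at $v$ keeps $r\ge0$ and decreases $|r|$ by $ar(v)/(1+a)>a\theta d(v)/2$. So the degrees of the pushed vertices, counted with multiplicity, sum to at most $2W$. At termination, $G_a\mu=x+G_ar\le x+\theta$ by (P2). The output is therefore a cover of volume at most $2W$.

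**Total size of recursive calls.** The sources passed to the children of one call have total mass at most $2\kappa T|\mu|$. Their sizes therefore sum to at most
$$\frac{2\kappa T|\mu|}{q^2a\,\tau/\kappa}=BW,\qquad B:=56\kappa^2h^3. \tag{6}$$
The powers of $q$ cancel, which is the source of the speedup.

**Parameters.** Let the root have parameter $a_0<1$ and size $W_0>1$. Set
$$\Lambda=\log_2\frac{4W_0}{a_0\delta},\quad k=\left\lceil\sqrt{\frac{\log_2(1/a_0)}{\log_2\Lambda}}\right\rceil,\quad q=\lceil a_0^{-1/(2k)}\rceil,\quad h=\lceil C\Lambda\rceil .$$
Since $q^{2k}a_0\ge1$, the recursion has depth at most $k$. By (6), the sizes of all calls sum to at most $Z=(k+1)B^kW_0$.

We have $B=O(h^5)$ and $k=O(\sqrt\Lambda)$. So $\log_2(14hZ/\delta)\le\Lambda+O(\sqrt\Lambda\log h)$, and a sufficiently large absolute constant $C$ ensures
$$2^h\ge14hZ/\delta. \tag{7}$$

**Correctness.** Condition on the input of a call that reaches line 3. By (P2), at most $W$ vertices $v$ have $(G_a\mu)(v)>\theta$. For such a vertex and a random sample $u$, the variable $aG_a(v,u)$ lies in $[0,1]$ and has mean greater than $1/W$. By Chernoff and union bounds, all these vertices satisfy $(G_a\tilde\mu)(v)>\theta/2$, except with probability $We^{-h}$.

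Suppose the children return correct covers. The dyadic decomposition, together with $\hat\mu_i\ge H_a^{S_i}\tilde\mu$, gives (3) for $\tilde\mu$. Inequality (7) gives $|\tilde\mu|/a=W\theta\le2^hq\tau$. By Lemma 5, $S_T$ is an $(a,\theta/2)$-cover of $\tilde\mu$. It is therefore an $(a,\theta)$-cover of μ.

Run each linear solve with failure probability $2^{-h}/T$. Until the first failure, the size bounds hold and at most $Z$ calls pass line 1. So the probability of any failure is at most $Ze^{-h}+Z2^{-h}\le\delta$. We abort if the time bound below is exceeded.

**Time.** By (6) and induction, a call of size $W$ at depth $i$ returns volume at most $2B^{k-i}W$.

Charge the cost of reading a call's input to its parent. A call that reaches line 3 performs $T$ solves. It builds $T$ vectors, each with support size $O(hW+B^{k-i}W)$, and uses each in at most κ block sums. All solver and dictionary logarithms are $h^{O(1)}$, so the call's own cost is at most $qh^{O(1)}B^{k-i}W$.

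The sizes at depth $i$ sum to at most $B^iW_0$. Apart from reading the root's input, the total cost is thus
$$(k+1)\,q\,h^{O(1)}B^kW_0=a_0^{-1/(2k)}\Lambda^{O(k)}W_0=\tilde O(\Gamma(a_0)W_0).\qquad∎$$

## 5. Proof of Theorem 1

We use two elementary facts. First, every entry of $M_az$ satisfies $|(M_az)(v)|\le(2+a)\|z\|_\infty d(v)$. Second, for $\mu\ge0$,
$$M_az\le\mu\quad\Longrightarrow\quad M_az_+\le\mu, \tag{8}$$
where $z_+=\max\{z,0\}$. Indeed, $(M_az_+)(v)\le(M_az)(v)$ where $z(v)>0$, and $(M_az_+)(v)\le0$ elsewhere.

**Lemma 7.** Within the time bound of Proposition 6, one can compute $x\ge0$ with
$$M_ax\le\mu,\qquad0\le G_a\mu-x\le\theta,\qquad\operatorname{vol}(\operatorname{supp}x)\le4W.$$

**Proof.** Find an $(a,\theta/4)$-cover $S$. Compute $y$ supported in $S$ with $\|y-G_a^S\mu\|_\infty\le a\theta/16\le\theta/8$. Put $x=(y-\theta/2)_+$.

By (P4), $M_aG_a^S\mu\le\mu$, so
$$M_a(y-\theta/2)\le\mu+\tfrac14a\theta d-\tfrac12a\theta d\le\mu.$$
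By (8), $M_ax\le\mu$, and hence $x\le G_a\mu$. By (2), $G_a\mu-x\le\theta/4+\theta/8+\theta/2\le\theta$. Finally, $G_a\mu>\theta/4$ on $\operatorname{supp}x$, so (P2) bounds the volume. ∎

Lemma 7 bounds the potential of the residual. To bound the residual itself, we apply it at geometrically increasing values of $a$.

Put $J=\lceil\log_2(1/a)\rceil$, $a_j=2^ja$, $\beta=\varepsilon/(2J+2)$ and $\mu_0=\mu$. For $j=0,\dots,J$, apply Lemma 7 to $(a_j,\mu_j,\beta/a_j)$. Call the output $x_j$, and set $\mu_{j+1}=\mu_j-M_{a_j}x_j$. Then
$$\mu_{j+1}\ge0,\qquad|\mu_{j+1}|\le1,\qquad G_{a_j}\mu_{j+1}\le\beta/a_j.$$

For $x=\sum_jx_j$, telescoping gives
$$\mu-M_ax=\mu_{J+1}+\sum_{j=1}^J(a_j-a)Dx_j\ \ge0 .$$
For $j\ge1$, we have $x_j\le G_{a_j}\mu_j\le G_{a_{j-1}}\mu_j\le2\beta/a_j$. So each term of the sum is at most $2\beta d$. By (P1) and $a_J\ge1$, also $\mu_{J+1}\le(1+a_J)(\beta/a_J)d\le2\beta d$. The residual is therefore at most $\varepsilon d$.

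Each of the $J+1$ instances has size at most $1/\beta$. This gives the time and volume bounds. ∎

## 6. Regularized PageRank and clustering

### Proof of Theorem 2

*Locating the support.* A search truncated at volume $1/\rho$ tests whether $\operatorname{vol}(V)\le1/\rho$. If so, take $S=V$.

Otherwise, let $x^*$ be a minimizer, with support $U^*$. Optimality gives $(L+aD)x^*=\mu-\rho d$ on $U^*$. Summing over $U^*$ shows that $\operatorname{vol}(U^*)\le1/\rho$, so $U^*\ne V$. Summing instead over a level set $U=\{x^*>t\}$, with $t\ge0$, gives
$$\sum_{uv\in E,\ u\in U,\ v\notin U}\big(x^*(u)-x^*(v)\big)\le1.$$
All terms are positive, so $x^*$ changes by at most 1 along any edge. Every vertex is within $|U^*|$ steps of $V\setminus U^*$, and hence $x^*\le1/\rho$.

Let $x$ be the output of Theorem 1 with parameters $a'$ and $\rho/2$. Since $a'-a\le\rho^2/2$,
$$M_{a'}x^*\le\mu-\rho d/2\le M_{a'}x\quad\text{on }U^*.$$
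A positive maximum of $x^*-x$ would lie in $U^*$ and would make $M_{a'}(x^*-x)$ positive there. This is impossible, so $x^*\le x$. Thus $S=\operatorname{supp}x$ contains $U^*$ and has volume $\tilde O(1/\rho)$.

*Solving on $S$.* We use the theorem of Chen, Peng and Wang (FOCS 2021). Let $L'$ be the Laplacian of an explicitly given connected weighted graph with $m'$ edges, and let $\mathbf 1^\top c\ge0$. Then $\min_{z\ge0}\frac12z^\top L'z+c^\top z$ can be solved to relative error ζ, with high probability, in time $\tilde O(m'\log(1/\zeta))$. Here we allow logarithms of the numerical range.

Take the subgraph induced by $S$ and add a vertex $g$. Join each $v\in S$ to $g$ with weight $ad(v)+|N(v)\setminus S|$. Put $c=\rho d-\mu$ on $S$ and $c(g)=1$. If $g$ is isolated, omit it, and the problem is already the original one.

When $z(g)=0$, the new objective equals $F$. Replacing any feasible $z$ by $(z-z(g))_+$ increases neither the quadratic term nor the linear term, the latter because $\mu(S)\le1$. So the two minima agree, and approximate solutions transfer.

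The minimum has magnitude at most $1/\rho$ when $\operatorname{vol}(V)>1/\rho$, and at most $1/a$ otherwise. Additive accuracy therefore costs only logarithmic factors. ∎

**Consequence for very small $a$.** Take $\rho=\varepsilon/2$ and $a>0$. Optimality gives $0\le\mu-M_ax^*\le\rho d$. By strong convexity, Theorem 2 yields $y$ with $\|y-x^*\|_\infty\le\xi:=a\varepsilon/24$.

The vector $x=(y-3\xi/a)_+$ satisfies $M_ax\le\mu$ by (8). Its residual is at most $(\rho+12\xi/a)d=\varepsilon d$. So a single-source ε-approximate PageRank vector can also be computed in time $\tilde O(\varepsilon^{-1-\eta})$, with only polylogarithmic dependence on $1/a$.

### Proof of Theorem 3

If $\phi<1/K$, then $C$ has no boundary, so $C=V$ and a truncated search finds it. Otherwise, put $a=4\phi$ and $\theta=1/(8aK)$. Apply Lemma 7 to $\mu=e_s$, and return the nonempty set $\{x>t\}$, $t\ge0$, of least conductance. Since $W=8K$ and $1/a\le K$, the time and volume bounds follow.

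*Good seeds.* Let $d_C$ and $d_{\bar C}$ be the restrictions of $d$ to $C$ and its complement. Put $u=G_ad_{\bar C}$, so $0\le u\le1/a$. By reversibility, $au(s)$ is the mass of $\operatorname{pr}(e_s)$ outside $C$. Moreover,
$$a\,u^\top d_C=u^\top(M_a-L)\mathbf 1_C=-u^\top L\mathbf 1_C\le|\partial C|/a\le\operatorname{vol}(C)/4.$$
So seeds with $au(s)\le1/2$ form at least half the volume of $C$. For such a seed,
$$\sum_vd(v)(x(v)-2\theta)_+\ge\frac1{2a}-3K\theta=\frac1{8a}.$$

*The sweep.* Put $f=(\sqrt x-\sqrt\theta)_+$ and $g=\ln\max\{1,x/\theta\}$, entrywise. Where $x\ge2\theta$ we have $f^2\ge x/12$. Hence $f^\top Df\ge1/(96a)$.

Cauchy–Schwarz, applied to the integral of $1/(2\sqrt t)$, gives
$$(f(v)-f(w))^2\le\tfrac14(x(v)-x(w))(g(v)-g(w)).$$
Sum over edges and use $Lx\le e_s$, $g\ge0$ and $x\le1/a$. This yields
$$f^\top Lf\le\tfrac14g^\top Lx\le\tfrac14\ln(8K).$$

The sweep form of Cheeger's inequality says that every nonzero $f\ge0$ has a nonempty level set $\{f>t\}$, $t\ge0$, with $\Phi\le\sqrt{2f^\top Lf/f^\top Df}$. Here this is at most $\sqrt{192\phi\ln(8K)}$. Level sets of $f$ are level sets of $x$. ∎

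## 7. Effective resistance

Recall that $R(s,t)=c^\top L^+c$, where $c=e_s-e_t$.

### Upper bound

We push from both terminals and sample the remainder, as Cui, Wang and Wei do. Put $\rho=\gamma\varepsilon^{2/3}$. If $\operatorname{vol}(V)\le3/\rho$, read the graph and use the linear solver. Assume otherwise.

*Pushing.* Put $a=\gamma$, $J=\lceil\log_2(3/\rho)\rceil$ and $\nu_0=e_s$. For $0\le i<J$, apply Theorem 1 to $\nu_i$ with accuracy $\rho/(3J)$. Call the output $x_i$ and its residual $r_i$, and set $\nu_{i+1}=aDx_i$.

Then $\nu_i-Lx_i=r_i+\nu_{i+1}$, so $|\nu_{i+1}|\le1$. With $x^s=\sum_ix_i$, the vector
$$r^s:=e_s-Lx^s=\sum_ir_i+\nu_J$$
is a probability vector.

We have $\nu_J\le(aDG_a)^Je_s$ and $aDG_a=D^{1/2}\,a(\mathcal L+aI)^{-1}D^{-1/2}$. The nontrivial eigenvalues of $a(\mathcal L+aI)^{-1}$ lie in $[0,1/2]$. Hence
$$\nu_J\le d/\operatorname{vol}(V)+2^{-J}d\le\tfrac23\rho d,$$
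and so $r^s\le\rho d$. Construct $x^t$ and $r^t$ in the same way. This takes time $\tilde O(\Gamma(\gamma)/\rho)$, with total failure probability at most $0.1$.

Put $x=x^s-x^t$ and $r=r^s-r^t$. Since $c=Lx+r$ and $r\perp\mathbf 1$,
$$R(s,t)=x^\top(c+r)+r^\top L^+r.$$
We compute the first term directly.

*Sampling.* Let $P=(I+D^{-1}A)/2$ and $f=D^{-1}r$. Then $\|f\|_\infty\le\rho$ and $r^\top D^{-1}r\le2\rho$. The spectral expansion gives
$$r^\top L^+r=\tfrac12\sum_{j\ge0}r^\top P^jf.$$
The terms with $j\ge\ell:=\lceil(2/\gamma)\ln(4/\varepsilon)\rceil$ contribute at most $(2\rho/\gamma)e^{-\gamma\ell/2}\le\varepsilon/2$.

Run lazy walks $(X_j)$ and $(Y_j)$ with starting distributions $r^s$ and $r^t$. The variable $\frac12\sum_{j<\ell}(f(X_j)-f(Y_j))$ is unbiased for the truncated sum and has magnitude at most $\ell\rho$.

By Chebyshev's inequality, the mean of $\lceil40(\ell\rho/\varepsilon)^2\rceil=\tilde O(\varepsilon^{-2/3})$ independent copies has error at most $\varepsilon/2$ with probability $0.9$. The walks take time $\tilde O(\gamma^{-1}\varepsilon^{-2/3})$. ∎

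### Lower bound

*Construction.* Take integers $k\ge3$ and $6400\le w\le\varepsilon^{-2/3}$. Place $w$ gadgets between $s$ and $t$. Each gadget consists of:

- a complete bipartite graph on $\{u_0,\dots,u_k\}$ and $\{v_0,\dots,v_k\}$;
- a disjoint primed copy of that graph;
- the edges $su_0$ and $u_0't$.

For $1\le i,j\le k$, *swap $(i,j)$* replaces $u_iv_j,\ u_i'v_j'$ by $u_iv_j',\ u_i'v_j$, keeping adjacency-list positions. This is the Bertram–Jensen swap. Any fixed number of leaves may be attached to $s$ as padding.

Under the distribution $\mathcal D_p$, each gadget independently receives one uniformly random swap with probability $p$, and none otherwise. We compare $p=1/2$ with $p=1/2+\beta$, where $\beta=20/\sqrt w\le1/4$.

Let $X$ count the swapped gadgets. By Chebyshev's inequality, $|X-pw|\le5\sqrt w$ with probability at least $0.99$. Call such an instance *typical*. Typical instances have $X\ge w/4$.

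*Resistance.* Unswapped gadgets carry no current. All swapped gadgets are isomorphic, so they have a common resistance $R_0$. The two terminal edges give $R_0\ge2$, and the path $s,u_0,v_j,u_i',v_0',u_0',t$ gives $R_0\le6$.

Thus $R(s,t)=R_0/X$. Its typical ranges under the two distributions are separated by at least $2\cdot10\sqrt w/w^2\ge20\varepsilon$.

*Spectral gap.* Fix a typical instance and $f:V\to\mathbb R$. Every gadget vertex is within three steps of $s$ or $t$ inside its gadget. Its squared difference from that terminal is therefore at most three times the gadget's contribution to $f^\top Lf$. Also,
$$(f(s)-f(t))^2\le R(s,t)\,f^\top Lf\le(24/w)f^\top Lf.$$
Each gadget has volume $O(k^2)$, we have $d(t)=w$, and each padding leaf contributes only the energy of its own edge. Summing gives
$$\sum_vd(v)(f(v)-f(s))^2=O(k^2)\,f^\top Lf.$$
Hence $\lambda_2(\mathcal L)\ge c_0/k^2$ for an absolute constant $c_0>0$.

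If $k^2\le c_0/\gamma$, typical instances satisfy the promise. A correct estimator then identifies the distribution with probability at least $0.99\cdot\frac23=0.66$.

*Information per query.* Encode the instance by $w$ rows of $k^2$ bits, one bit for each possible swap. The vertex set and all degrees are fixed. Each list position and each vertex pair is affected by at most one swap. A swap replaces a neighbor by one of equal degree, so sorted positions are preserved when ties are broken by list position. Every allowed query can therefore be answered by reading at most one bit.

A bit that was already read, or whose row has already revealed a 1, carries no information. A fresh bit in a row with $z$ known zeros equals 1 with probability
$$g_z(p)=\frac{p}{k^2-zp}.$$
For $p\in[1/2,3/4]$, we have $1/(2k^2)\le g_z(p)\le1/3$ and $0\le g_z'(p)\le16/k^2$. The inequality $\mathrm{KL}(\mathrm{Ber}(x)\,\|\,\mathrm{Ber}(y))\le(x-y)^2/(y(1-y))$ shows that one read contributes at most $768\beta^2/k^2$ to the divergence between the two transcript distributions.

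Success probability $0.66$ requires total variation distance at least $0.32$. By Pinsker's inequality, the divergence is then at least $0.2$. The chain rule forces
$$\Omega(k^2/\beta^2)=\Omega(k^2w)$$
queries.

Finally, choose $k$ and $w$ to maximize $k^2w$ subject to the constraints above and to $w(2(k+1)^2+2)\le m$. Pad the graph to exactly $m$ edges. Then $k^2w=\Omega(\min\{m,\gamma^{-1}\varepsilon^{-2/3}\})$, which proves Theorem 4. ∎

## 8. What remains open

The algorithms are randomized and are proved here for unweighted undirected graphs. The overhead Γ is subpolynomial but not polylogarithmic. Theorems 1 and 4 determine the optimal polynomial exponents, and whether Γ can be replaced by a polylogarithmic factor remains open.
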